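# Mating of trees at $\gamma=0$: the conformal geometry of causal triangulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** The uniform infinite causal triangulation is a critical random tree glued to its own dual. It corresponds to the endpoint $\gamma=0$ of the mating of trees, where Liouville quantum gravity degenerates. We determine its conformal geometry to leading order. The ball of radius $r$ has conformal radius $r^{(1+o(1))\log r}$. At scale $t$ the uniformizing map is asymptotically affine, and it compresses the horizontal direction by the factor $\pi^{-1}\log t$. As an application, the effective resistance to distance $r$ is of order $(\log r)^2$. The earlier bounds were $\log r$ and $e^{C\sqrt{\log r}}$. The proof combines an identity for the dissipation of Dirichlet energy under isometric welding with a renormalization argument.

## 1 Introduction

A *causal triangulation* is a rooted triangulation of the plane in which, for every $h\ge1$, the vertices at distance $h$ from the root span a single cycle. We call this cycle *level* $h$ and write $Z_h$ for its length. Ambjørn and Loll [AL] introduced these triangulations as a model of Lorentzian quantum gravity. They are in bijection with plane trees. The *uniform infinite causal triangulation* $\mathcal T$ corresponds to the critical geometric Galton–Watson tree conditioned to survive [DJW]. Making every triangle equilateral turns $\mathcal T$ into a Riemann surface, as in [GR].

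One motivation for studying this surface comes from the work of Viklund and Wang [VW]. They showed that the Loewner energy of a curve measures the Dirichlet energy dissipated in an isometric conformal welding. They interpreted this, and a related identity for complex fields, as the $\gamma\to0$ limits of the quantum zipper and of the mating of trees theorem [DMS]. In the latter, a $\gamma$-Liouville quantum gravity (LQG) surface is glued from two trees whose contour functions have correlation $-\cos(\pi\gamma^2/4)$.

At $\gamma=0$ one tree is the dual of the other, which is the situation of $\mathcal T$. There the Liouville field disappears, but the discrete surface still has a random conformal structure. The purpose of this paper is to find it.

### 1.1 Conformal radius and resistance

Let $B_r$ be the disk in $\mathcal T$ bounded by level $r$. Write $\operatorname{CR}(B_r)$ for its conformal radius at the root, in any fixed local coordinate.

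**Theorem 1.1 (Conformal radius).** *As $r\to\infty$,*
$$\frac{\log\operatorname{CR}(B_r)}{(\log r)^2}\longrightarrow1\qquad\text{in probability.}$$

For $\gamma$-LQG with $\gamma>0$, Euclidean and intrinsic sizes are related by power laws. Theorem 1.1 shows that this fails at the endpoint.

Let $R_r$ be the effective resistance between the root and level $r$ in the graph of $\mathcal T$. Durhuus, Jonsson and Wheater [DJW] proved recurrence using the Nash-Williams criterion, which gives a lower bound of order $\log r$. Curien, Hutchcroft and Nachmias [CHN] proved an upper bound $e^{C\sqrt{\log r}}$ for causal maps and deduced that the spectral dimension is $2$. We know of no sharper earlier bounds. Theorem 1.1 gives the true order, see Appendix A.

**Corollary 1.2 (Resistance).** *The sequences $R_r/(\log r)^2$ and $(\log r)^2/R_r$ are tight.*

### 1.2 Asymptotic flatness

Theorem 1.1 comes from a description of the conformal structure at each scale. Let $\mathcal C(L,t)$ be the causal triangulation of a cylinder of height $t$, grown from a cycle of $L$ edges (Section 2.1). Choose a bottom vertex uniformly as the origin. On the universal cover, let $s$ be the height of a point, and let $x$ be the signed number of edges from the origin to its ancestor on the bottom level.

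**Theorem 1.3 (Flatness).** *Let $t\to\infty$ through powers of $2$, and let $t(\log t)^5\le L\le t^2$. Let $\Phi$ map the universal cover of $\mathcal C(L,t)$ conformally onto $\mathbb R\times(0,1)$, taking the bottom to $\mathbb R$ and the origin to $0$. Then for every $M$,*
$$\sup_{|x|\le Mt\log t}\left|\Phi-\frac{\pi x}{t\log t}-i\,\frac st\right|\longrightarrow0\qquad\text{in probability.}$$

Thus the surface is flat in the limit, as the value $\gamma=0$ suggests. However, a conformal square of height $t$ is $\pi^{-1}t\log t$ edges wide.

### 1.3 Mating of trees discussion and heuristics

The following computation is not rigorous, but it explains the constants. Suppose that at scale $t$ the surface looks flat with aspect ratio $\Lambda$. Branching changes horizontal lengths by a white noise of variance $2$. The perturbation $f$ of the height that restores harmonicity solves Poisson's equation with this noise as its source. In conformal coordinates, $\mathbb E|\nabla f|^2=1/(\pi\Lambda)$ per unit of $\log t$. This is the relative loss of vertical conductance, so $d\Lambda/d\log t=1/\pi$.

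The Gaussian action of the noise is a multiple of $\Lambda$ times the Dirichlet energy of the complex field $\nabla f$. Comparing with the action in [VW] suggests the following table.

| Mating of trees, $\gamma>0$ | Causal triangulation |
|---|---|
| Two correlated trees | A tree and its dual |
| Fixed coupling $\gamma^2$ | Effective coupling of order $1/\log t$ |
| Multifractal uniformizing map | Asymptotically affine uniformizing map |
| Conformal radius $r^{c}$ | Conformal radius $r^{\log r}$ |

The proof has three parts.

1. A dissipation identity along a Loewner chain gives $\Lambda\le C\log t$ (Section 2.2). It is a form of Hadamard's variational formula. It plays the role of the welding identity in [VW], whose results we do not use.
2. We justify the computation above over a range of scales $[t,t^{1+\delta}]$ by constructing test functions in both directions (Sections 3.1–3.3).
3. We show that the surface is flat at any scale where $\Lambda$ is nearly constant. This allows the second step to be iterated (Section 3.4).

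Scale-by-scale homogenization was used for critical diffusions in [CMOW] and [ABK]. The choice of scales at which a monotone quantity is nearly constant is standard in homogenization [AKM], and random conformal structures were homogenized in [IM]. Lemma 3.3 is a martingale version of the lower bound for random matchings [AKT]. Its proof follows the idea in [AST] of truncating a solution of Poisson's equation.

**Conventions.** We write $\mathcal D(F)=\int|\nabla F|^2$ and $\mathbb T=\mathbb R/\mathbb Z$. Circles carry normalized length. The scales $t,T,H$ are powers of $2$, and $k=\log t$. An event has *overwhelming probability* if it fails with probability $O(t^{-A})$ for every $A$.

## 2 Preliminaries

The modulus of an annulus is the ratio of height to circumference of the conformally equivalent flat cylinder. Its reciprocal is the least energy of a function equal to $0$ and $1$ on the two boundaries. The modulus itself is the least energy of a degree one map to $\mathbb T$.

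A *cutoff* on a quadrilateral is a function with values in $[0,1]$ that equals $0$ on the left side and $1$ on the right side. The least energy of a cutoff is the extremal distance between top and bottom.

We use the following classical results.

* **Teichmüller's module theorem** [Ah]. An essential subannulus of a flat cylinder with modulus at least $1$ contains a horizontal circle.
* **The Lebedev–Milin inequality** [Du], in dual form. For a probability density $\nu$ on the unit circle,
$$E(\nu):=\iint\log\frac1{|z-z'|}\,d\nu\,d\nu\le\int\nu\log\nu.\tag{2.1}$$
* **The Mikhlin theorem** [St]. A Fourier multiplier on $\mathbb T\times\mathbb R$ with $|\partial^\alpha\mathsf m(\zeta)|\le C|\zeta|^{-|\alpha|}$ for $|\alpha|\le3$ is bounded on $L^2$ and of weak type $(1,1)$. The bounds depend only on $C$.
* **Lipschitz truncation** [DMSt]. Let $F\in W_0^{1,4}(\mathbb T\times I)$, where $I$ is an interval, and let $\ell>0$. There is a $C\ell$-Lipschitz function $F_\ell$ with zero boundary values and $\|\nabla(F-F_\ell)\|_2^2\le C\ell^{-2}\|\nabla F\|_4^4$.

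### 2.1 Causal cylinders

A *layer* with $p$ bottom edges and $q$ top edges is a cyclic sequence of $p$ up-triangles, based on the bottom, and $q$ down-triangles, based on the top. The base of a down-triangle is a *child* of the base of the nearest up-triangle to its left.

The *ray* from a vertex is the path that always takes the rightmost upward edge. The rays from the ends of an interval of edges enclose the *tube* of its descendants. The height $s$ is extended linearly to each triangle.

The cylinder $\mathcal C(L,H)$ has $H$ layers and $Z_0=L$. Its edges have independent numbers of children, with law $(2^{-j-1})_{j\ge0}$. In $\mathcal T$, the $H$ layers above a level of size $L$ have the law of $\mathcal C(L,H)$ weighted by $Z_H/L$.

Given the sizes $(Z_h)$, the layers are independent and uniform. In particular the law is invariant under left-right reflection, and we have:

**(R)** *Given the sizes, the parts below and above any level are independent, and they are glued with a uniform rotation.*

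Identify each level with $\mathbb T$ by normalized length. For a slab of height $t$, let $\phi$ map bottom to top along rays, and let $\psi$ map top to bottom by taking ancestors. These monotone maps are generalized inverses of each other.

**Lemma 2.1.** *Condition on the sizes. Suppose they are all $(1+o(1))L$ and that $\eta:=2t/L\to0$. For a function $\varphi$, let $M=\int\varphi\circ\psi-\int\varphi$. Then*
$$\mathbb EM=0,\qquad\mathbb EM^2=(1+o(1))\,\eta\operatorname{Var}\varphi,\qquad\mathbb EM^4\le C\big(\eta^2\|\varphi\|_2^4+\eta^3\|\varphi\|_4^4\big).$$
*The same holds with $\phi$ in place of $\psi$.*

*Proof.* Pass $\varphi$ on to descendants, and write $\langle\cdot\rangle_h$ for the average over level $h$. In one layer, the offspring numbers form a uniform composition of $q$ into $p$ parts. So $\langle\varphi\rangle_h$ is a martingale. Its increments have conditional variance $\frac{p+q}{q(p+1)}\operatorname{Var}_h\varphi$, and conditional fourth moment at most $C(L^{-2}\langle\varphi^2\rangle_h^2+L^{-3}\langle\varphi^4\rangle_h)$.

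Summing the variances gives the second formula. Applied to $\varphi^2$, it gives $\mathbb E\langle\varphi^2\rangle_h^2\le\|\varphi\|_2^4+C\eta\|\varphi\|_4^4$. The third bound then follows from Rosenthal's inequality for martingales.

For $\phi$, use that the numbers of up-triangles with apex at the successive top vertices also form a uniform composition. ∎

### 2.2 Isometric welding and energy dissipation

Let $S$ be a conformal disk with a marked interior point and a local coordinate there. Uniformize it by the unit disk, and regard boundary measures as measures on the unit circle. For a probability measure $\nu$ on $\partial S$, set
$$\mathcal I(S,\nu)=\log\operatorname{CR}(S)+2E(\nu).$$

By Thomson's principle, $\mathcal I/2\pi$ is the least energy of a unit flow from the marked point with exit distribution $\nu$, after the logarithmic divergence at that point is subtracted. Similarly, if $\nu$ has total mass zero, then $E(\nu)/\pi$ is the least energy of a flow with boundary flux $\nu$. Hence, when $S$ is enlarged and $\nu$ is carried to the new boundary by a flow, these quantities increase by at most the energy of that flow.

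Weld a flat cylinder of circumference $2\pi$ and height $\tau$ to $\partial S$, matching normalized lengths. Call the result $S_\tau$. Let $\mu_\tau$ be the density of normalized length on $\partial S_\tau$. Let $\nu$ have bounded density with respect to length, and let $\nu_\tau$ be its vertical translate. Write $\mathcal H$ for the Hilbert transform on the circle.

**Lemma 2.2 (Dissipation).** *For $\tau>0$,*
$$\frac d{d\tau}\mathcal I(S_\tau,\nu_\tau)=\int\frac{\nu_\tau^2-(\mathcal H\nu_\tau)^2}{\mu_\tau}\ \le\ \int\frac{\nu_\tau^2}{\mu_\tau}-\frac4{\pi^2}\Big(\int\nu_\tau\log\nu_\tau\Big)^2.$$

*Proof.* We drop the index $\tau$. The boundary is analytic, and $(S_\tau)$ is a Loewner chain driven by the density $\rho=1/\mu$. Thus $\frac d{d\tau}\log\operatorname{CR}=\int\rho$, and boundary points move with angular velocity $-\mathcal H\rho$. It follows that $\frac d{d\tau}E(\nu)=\int\nu\,\mathcal H\nu\,\mathcal H\rho$.

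Let $F=\nu+i\mathcal H\nu$, extended analytically to the disk, so that $F(0)=1$. Considering $F^2$ gives $\mathcal H(2\nu\mathcal H\nu)=1+(\mathcal H\nu)^2-\nu^2$. Therefore
$$2\frac d{d\tau}E(\nu)=\int\rho\,\big(\nu^2-(\mathcal H\nu)^2-1\big),$$
which proves the identity.

Next, $\operatorname{Re}\int F\log F=0$ and $|\arg F|\le\pi/2$. Hence
$$\int\nu\log\nu\le\int\nu\log|F|\le\frac\pi2\int|\mathcal H\nu|\le\frac\pi2\Big(\int\frac{(\mathcal H\nu)^2}\mu\Big)^{1/2}.\qquad∎$$

A *narrow tube* of height $t$ is the tube above $t/2$ consecutive edges. We call it *open* if it survives to height $t$ and has a cutoff of energy at most $C_0\log t$.

**Proposition 2.3.** *For a suitable $C_0$, a narrow tube is open with probability at least $c>0$, uniformly in $t$.*

*Proof.* With probability bounded below, all level sizes in the tube lie in $[t/4,t]$. Condition on such a sequence of sizes.

In every triangle, replace the trapezoid lying in the middle third of its layer by a unit square. This changes moduli by a bounded factor, and each layer now contains a flat band. Double the tube across its sides, and attach the unit disk along the bottom. Let $S_h$ be the part below level $h$, and let $\nu_h$ be the uniform measure on its boundary. Then $\mathcal I_h=\mathcal I(S_h,\nu_h)$ satisfies $\mathcal I_0=0$.

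For an edge $e$ of level $h$, let $\nu_e$ be uniform on $e$ and its mirror image. Set
$$\Gamma_h=\frac1{Z_h}\sum_eE(\nu_e-\nu_h).$$
Let $\xi_e$ be the number of children of $e$. We pass from level $h$ to level $h+1$ in four steps.

1. Replace $\nu_h$ by $\sum_e\xi_e\nu_e/Z_{h+1}$. The $\xi_e$ are exchangeable, with fixed sum and bounded variance. So the conditional mean of $\mathcal I$ increases by at most $C\Gamma_h/t$.
2. In the lower third of the layer, carry the mass of $e$ to the squares of its $\xi_e$ down-triangles, in equal parts. The cost is at most $Ct^{-2}\sum_e(1+\xi_e)^3$, which has mean $O(1/t)$.
3. Cross the flat band, whose modulus is of order $1/t$. By Lemma 2.2, $\mathcal I$ increases by at most $(C-c\,\mathcal S_h^2)/t$. Here $\mathcal S_h$ is the infimum over the band of $\int\nu_\tau\log\nu_\tau$.
4. Cross the upper third of each down-triangle, at total cost $O(1/t)$.

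At each height in the band, $\nu_\tau$ is the average of $Z_{h+1}$ probability measures with disjoint supports, one for each edge of level $h+1$. By (2.1), the average of their energies is at most $\log Z_{h+1}+\int\nu_\tau\log\nu_\tau$. Centering them only lowers this average, and each can be carried to level $h+1$ at bounded cost. Thus $\Gamma_{h+1}\le C(\log t+\mathcal S_h)$. Likewise $\Gamma_0\le\log t$.

Summing over the layers,
$$\mathbb E\,\mathcal I_t\le C\log t+\frac1t\sum_{h<t}\mathbb E\big[C\mathcal S_h-c\,\mathcal S_h^2\big]\le C'\log t.$$
The modulus of the doubled tube is at most $\log\operatorname{CR}(S_t)/2\pi\le\mathcal I_t/2\pi$. Markov's inequality completes the proof. ∎

### 2.3 Effective conductivity

A *block* of height $T$ is the tube above $T\lceil\log T\rceil^3$ edges. Let $u$ be harmonic in the block and equal to $s$ on its whole boundary. Define
$$\sigma(T)=\frac{\mathbb E\,\mathcal D(u)}{T^2\lceil\log T\rceil^3}.$$

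On a cylinder we define the *block potential* $u$ at scale $T$ as follows. Cut the cylinder into slabs of height $T$. Cut each slab into blocks, starting from a uniformly chosen edge. Use the function above in each block, and use $s$ in the remainder. Then $|u-s|\le T$.

Let $T(t)$ be the largest power of $2$ not exceeding $te^{-\sqrt k}$.

**Lemma 2.4.**

1. *We have $c/\log T\le\sigma(T)\le C$.*
2. *Let $U$ be harmonic on $\mathcal C(L,t)$ with boundary values $s$. Then $\mathbb E\mathcal D(U)=(1+o(1))\sigma(t)Lt$, uniformly in $L\ge tk^5/2$.*
3. *As $T\to\infty$, $\sigma(t)\le(1+o(1))\sigma(T)$ uniformly in $t\ge T$.*
4. *Let $T=T(t)$, and consider a cylinder of circumference and height at most $t^3$. With overwhelming probability the following holds in every slab of height $T$. The energy of $u$ above any $m\ge te^{-\sqrt k/2}$ consecutive bottom edges is $(1+o(1))\sigma(T)Tm$.*

*Proof.* For (1), each open narrow tube in a block contributes at least $T^2/(C_0\log T)$ to $\mathcal D(u)$. The upper bound follows from $\mathcal D(u)\le\mathcal D(s)$.

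The block potential at scale $t$ gives the upper bound in (2). For the lower bound, take the first and last open narrow tubes in a block. Their cutoffs give a function $\chi$ that vanishes on the sides of the block and equals $1$ between these two tubes. If there are fewer than two open tubes, put $\chi=0$.

The function $\chi U+(1-\chi)s$ competes with $u$. So $\|\nabla u\|_2\le\|\nabla U\|_2+Y$ on the block, where $\mathbb EY^2\le Ckt^2$. By (1), $kt^2=o(\sigma(t)t^2k^3)$. Summing over the blocks proves (2).

For (3), use the block potential at scale $T$ as a competitor in (2), with $L$ very large.

For (4), the block energies in a slab are independent. Each is at most a constant times the number of triangles in its block. After division by their mean, they therefore have exponential tails at scale $Ck$. An interval as in the statement contains at least $e^{\sqrt k/3}$ blocks. Apply Bernstein's inequality and a union bound. ∎

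## 3 Proofs of main results

Our main task is to prove the following asymptotics.

**Theorem 3.1.** *As $t\to\infty$, $\sigma(t)\log t\to\pi$.*

### 3.1 Coarse graining

In Sections 3.1–3.3 we let $t\to\infty$ along a sequence. We put $\sigma=\sigma(T(t))$, and $u$ is the block potential at scale $T(t)$. We are given $\Lambda\asymp k$, a small constant $\delta>0$, and $n,H,L$ with
$$\log n=(\pi\delta+o(1))\Lambda,\qquad n\le t^{1/4},\qquad H=nt,\qquad k^{-6}\le H/L\le k^{-1/3}.\tag{3.1}$$
Set $w=\Lambda t/L$, so that $\eta=2t/L=2w/\Lambda$.

Consider $\mathcal C(L,H+2t)$, with the height shifted to start at $-t$. *Coarse level* $i$ is at height $it$, for $-1\le i\le n+1$. Slab $i$ lies between coarse levels $i$ and $i+1$, and its maps are $\phi_i,\psi_i$. *Double slab* $i$ is the union of slabs $i-1$ and $i$. Let $\mathcal C'$ be the part between coarse levels $0$ and $n$.

Call the cylinder *regular* if all its sizes are within a factor $1\pm k^{-1/12}$ of $L$. By Doob's inequality, this fails with probability $O(k^{-A})$ for every $A$. Expectations below are restricted to regular cylinders. In each double slab we also discard the failure of Lemma 2.4(4), and of other events of overwhelming probability. Since $\mathcal D(s)$ has $L^2$ norm $O(LH)$, none of this affects our bounds on $\mathbb E[1/\operatorname{mod}]$.

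The functions we use on coarse levels vary on the scale $w$, which spans more than $t$ edges. We therefore ignore the rounding of positions to vertices. The total relative error is $O(n/t)$.

**Groups.** Fix $\varepsilon>0$ and let $N=\lceil\varepsilon\Lambda\rceil$. Cut each double slab into narrow tubes, starting from a uniform edge. Collect consecutive narrow tubes into *groups* containing $N$ open ones each. The last group absorbs the remainder. If $p_0$ is the probability of being open, the typical width of a group is $b=Nt/p_0$. Put $\beta=b/L$, so that $\beta\asymp\varepsilon w$.

For a group $Q$, let $I_Q$ and $I_Q'$ be its bottom and top arcs in $\mathbb T$. On slab $i$ define the measure
$$d\lambda_i=\frac{|\nabla u|^2}{\sigma tL}\,d\mathrm{area}.$$
The law of large numbers for the narrow tubes and Lemma 2.4(4) give:

**(G)** *For the groups of double slab $i$, the ratios $|I_Q|/\beta$, $|I'_Q|/\beta$, $\lambda_{i-1}(Q)/\beta$ and $\lambda_i(Q)/\beta$ tend to $1$ in every $L^p$, $p<\infty$, with respect to the measure $\beta\,\mathbb E\sum_Q$.*

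Let $\alpha_i=(1-|u/t-i|)_+$, and let $\nabla^\parallel$ denote the component of a gradient along $\nabla u$. In each group of double slab $i$, choose a cutoff $\chi_Q$ minimizing
$$r_Q=\frac b{\sigma\Lambda^2t}\int_Q\alpha_i\big(|\nabla\chi_Q|^2+\varepsilon^{-1}|\nabla^\parallel\chi_Q|^2\big),$$
up to a factor $1+1/k$. The average of the cutoffs of $N$ open tubes is a competitor. Hence
$$r_Q\le\frac{Ck}{\varepsilon\sigma\Lambda^2},\tag{3.2}$$
which is bounded by Lemma 2.4(1).

We call $\Lambda$ *admissible* if, for each $\varepsilon>0$, the expected proportion of groups with $r_Q>1+\varepsilon$ tends to $0$.

**Interpolation.** Suppose a number is assigned to each ray separating two groups of double slab $i$. Interpolate between these numbers using the $\chi_Q$, and call the result $g_i$. Write $\Delta_Q$ for increments across $Q$.

Let $G=\sum_i\alpha_ig_i$. On slab $i$,
$$\nabla G=t^{-1}(g_{i+1}-g_i)\nabla u+\alpha_i\nabla g_i+\alpha_{i+1}\nabla g_{i+1}.$$
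Young's inequality and convexity show that, on $\mathcal C'$,
$$\mathcal D(G)\le\frac{\sigma L}t\sum_i\Big[(1+\varepsilon)\int(g_{i+1}-g_i)^2\,d\lambda_i+\frac{w^2}\beta\sum_Qr_Q(\Delta_Qg_i)^2\Big].\tag{3.3}$$

### 3.2 A horizontal coordinate

In this subsection we condition on the sizes. Let $P_y$ be the Poisson kernel on $\mathbb T$, with multiplier $e^{-2\pi|m|y}$, and let $P$ be convolution with $P_w$. On the lifts of the coarse levels, define increasing functions by
$$X_{-1}(x)=x,\qquad X_{i+1}=P(X_i\circ\psi_i).$$
Set
$$j_i=X_i',\qquad a_i=PX_i-X_i,\qquad c_i=X_i-X_{i-1}\circ\psi_{i-1}.$$

These three functions depend only on the part below coarse level $i$. Note that $\int a_i=0$ and $\|a_i\|_2\le w\|j_i-1\|_2$.

Let $I$ be an arc of coarse level $i$ determined by the part above that level. By (R) and the Cauchy–Schwarz inequality, conditionally on that part,
$$\mathbb E\int_Ij_i=|I|,\qquad\operatorname{Var}\int_Ij_i\le|I|^2\,\mathbb E\|j_i-1\|_2^2.\tag{3.4}$$

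**Lemma 3.2.** *If $\delta$ is small, then uniformly in $i$ and $x$,*
$$\mathbb E\|j_i-1\|_2^2\le\delta+C\delta^2+o(1),\qquad\mathbb E\big|c_i(x)-a_{i-1}(\psi_{i-1}x)\big|^2=o(w^2).$$

*Proof.* For a probability measure $\nu$, let
$$F_l(\nu)=\|P^l\nu-1\|_2^2=\iint\big(P_{2lw}(x-x')-1\big)\,d\nu\,d\nu.$$
Since $j_{i+1}=P(\phi_i)_*j_i$, telescoping gives
$$\|j_i-1\|_2^2=\sum_{l=1}^{i+1}\big[F_l((\phi_{i-l})_*j_{i-l})-F_l(j_{i-l})\big].$$
Put $y=2lw$. The conditional mean of the $l$-th term is $\iint\kappa_l(x-x')\,j_{i-l}(x)j_{i-l}(x')$, where
$$\kappa_l(d)=\mathbb E\,P_y(d+D)-P_y(d),\qquad D=\phi_{i-l}(x+d)-\phi_{i-l}(x)-d.$$

Lemma 2.1, applied to an indicator, gives $\mathbb ED=0$, $\mathbb ED^2\le C\eta|d|$ and $\mathbb ED^4\le C\eta^2(|d|+\eta)^2$. Use Taylor's formula when $|D|\le(y+|d|)/2$, and the bound $|P_y-1|\le C/y$ otherwise. For $|d|\le1/2$ this yields
$$|\kappa_l(d)|\le\frac{Cy\,\mathbb ED^2}{(y+|d|)^4}+\frac{C\,\mathbb ED^4}{y(y+|d|)^4},\qquad\text{so}\qquad\|\kappa_l\|_1\le\frac{C\eta}y\le\frac C{\Lambda l}.$$

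Moreover, Lemma 2.1 for $\phi$ gives
$$\int\kappa_l=\mathbb E\,F_l(\phi_*dx)=(1+o(1))\,\eta\,(P_y(0)-1)\le\frac{1+o(1)}{\pi\Lambda l}.$$

Write $j=1+(j-1)$. The cross terms vanish. Summing over $l$ and using (3.1), we obtain
$$\mathbb E\|j_i-1\|_2^2\le\delta+o(1)+C\delta\max_{i'<i}\mathbb E\|j_{i'}-1\|_2^2.$$
The first claim follows by induction.

For the second claim, write $\psi=\psi_{i-1}$. The difference in question equals
$$\int_{\mathbb R}\frac w{\pi(w^2+d^2)}\big[X_{i-1}(\psi(x+d))-X_{i-1}(\psi(x)+d)\big]\,\mathrm dd.$$
By (3.4) and Lemma 2.1, the bracket has $L^2$ norm at most $C\sqrt{\eta|d|}$. So the integral has norm at most $C\sqrt{\eta w}=o(w)$. ∎

We next view the branching noise in the coordinates $(X,y)=(X_i,iw)$. For a function $f$ on $\mathbb T\times\mathbb R$, set
$$\Xi(f)=\sum_{i=-1}^{n-2}\int\big[f(X_i(\psi_ix),iw)-f(X_i(x),iw)\big]\,dx.$$
For deterministic $f$ this is a sum of martingale differences. Also put
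$$\Psi_i(x)=f(X_i(x),iw)-f\big(X_i(x)-c_i(x),(i-1)w\big).$$
If $f$ is supported in $\Sigma=\mathbb T\times(-w,(n-1)w)$, then
$$\sum_{i=0}^{n-1}\int\Psi_i=-\Xi(f).\tag{3.5}$$

**Lemma 3.3.** *There is a random smooth function $f$ supported in $\Sigma$, with $\|\nabla f\|_\infty\le C\delta^{3/8}$ and $w\|\nabla^2f\|_\infty=o(1)$, such that*
$$\frac1{nw}\,\mathbb E\Big[2\,\Xi(f)-\iint|\nabla f|^2\Big]\ge\delta-C\delta^{17/16}-o(1).$$

*Proof.* Write $\langle\cdot\rangle=(nw)^{-1}\mathbb E\iint$. All norms and measures of sets refer to $\langle\cdot\rangle$. We omit terms that are $o(1)$.

*Step 1: the noise is the divergence of a small vector field.* For $(i-1)w<y<iw$ define
$$W(X_i(x),y)=\frac1{j_i(x)}\big(c_i(x)/w,\ 1-j_i(x)\big),$$
and let $W=0$ outside $\Sigma$. Expanding $\Psi_i$ to first order in (3.5) gives
$$\Xi=\operatorname{div}W+\nabla^2\!\cdot\mathsf E+\mathsf B.\tag{3.6}$$
Here $\mathsf E$ is a matrix-valued measure of mass at most $C\sum_i\int(w^2+c_i^2)$, which has mean $O(nw^2)$. The measure $\mathsf B$ lives on $\partial\Sigma$ and has mass at most $4$.

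Split $W=W'+W''$ according as $j_i\ge1/2$ or $j_i<1/2$. The set $\{j_i<1/2\}$ has expected length at most $C\delta$. Since $dX=j_i\,dx$, Lemma 3.2 gives
$$\langle|W'|^2\rangle\le C\delta,\qquad\langle|W''|\rangle\le C\delta.\tag{3.7}$$

*Step 2: Poisson's equation.* Let $w'=kw$ and $w''=nw/k^7$. Then $w''\ll\min(1,nw)$ and $\log(w''/w')\sim\log n$. Let $0\le\mathsf m\le1$ be a radial multiplier satisfying uniform Mikhlin bounds. We take it supported on $1/w''\le|\zeta|\le1/w'$ and equal to $1$ on $2/w''\le|\zeta|\le1/(2w')$.

Let $\Xi'$ be defined like $\Xi$, with $f(X_i,iw)$ replaced by $f(X_i,iw)\mathbf 1_{\{j_i\ge1/2\}}$. Set
$$\mathcal K=\nabla(-\Delta)^{-1}\mathsf m,\qquad Y=\mathcal K\,\Xi',\qquad f_0=(-\Delta)^{-1}\mathsf m^2\,\Xi'.$$
The kernel of $\mathcal K$ has squared $L^2(\mathbb T\times\mathbb R)$ norm asymptotic to $(\log n)/2\pi$. Also $\eta/w=2/\Lambda$. By Lemma 2.1 and the orthogonality of martingale differences,
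$$\langle|Y|^2\rangle=\delta+O(\delta^2),\qquad\langle|\nabla f_0|^2\rangle\le\delta,\qquad\langle|\mathcal K(\Xi-\Xi')|^2\rangle\le C\delta^2.\tag{3.8}$$
The squared means subtracted in the variance formula are negligible because $w''\ll1$.

On $\{j_i\ge1/2\}$ we have $dx\le2\,dX$. So at each point the martingales defining $Y$ and $\nabla f_0$ have predictable variation at most $C\delta$. Rosenthal's inequality and Lemma 2.1 give
$$\langle|Y|^4\rangle+\langle|\nabla f_0|^4\rangle\le C\delta^2,\qquad\langle|f_0|^4\rangle\le C(w'')^4.\tag{3.9}$$
These functions decay rapidly, on the scale $w''$, outside $\Sigma$.

Let $Y'=\mathcal K\operatorname{div}W'$, so that $\langle|Y'|^2\rangle\le C\delta$. Apply $\mathcal K$ to (3.6). The terms $\mathsf E$ and $\mathsf B$ contribute $O(w/w')$ and $O(w''/nw)$ in $L^1$. By the Mikhlin theorem and (3.7), $\mathcal K\operatorname{div}W''$ is $O(\delta)$ in weak $L^1$. Together with (3.8), this shows that $\{|Y'-Y|>\delta^{3/4}\}$ has measure at most $C\delta^{1/4}$. Hölder's inequality and (3.9) now give
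$$-\langle W'\cdot\nabla f_0\rangle=\langle Y'\cdot Y\rangle\ge\delta-C\delta^{17/16}.\tag{3.10}$$

*Step 3: truncation.* Multiply $f_0$ by a cutoff in $y$ that vanishes near $\partial\Sigma$ and outside $\Sigma$, and varies on a scale between $w''$ and $nw$. Apply Lipschitz truncation with $\ell=\delta^{3/8}$. Then mollify at scale $w\sqrt k$.

The resulting $f$ has the stated support and derivative bounds. By (3.9), $\langle|\nabla(f-f_0)|^2\rangle\le C\delta^{5/4}$. Hence (3.6), (3.7) and (3.10) give
$$\frac{\mathbb E\,\Xi(f)}{nw}=-\langle W'\cdot\nabla f\rangle+O(\delta^{11/8})\ge\delta-C\delta^{17/16}.$$
Finally, $\langle|\nabla f|^2\rangle\le\delta+C\delta^{9/8}$ by (3.8). ∎

### 3.3 One step of renormalization

**Proposition 3.4.** *Assume (3.1), with $\delta$ smaller than an absolute constant, and suppose $\Lambda$ is admissible. Then, with an absolute constant $C$,*
$$\mathbb E\frac1{\operatorname{mod}\mathcal C'}\le\frac{\sigma L}H\big(1-\delta+C\delta^{17/16}+o(1)\big),\tag{3.11}$$
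$$\mathbb E\operatorname{mod}\mathcal C'\le\frac{\sigma\Lambda^2H}L\big(1+\delta+C\delta^2+o(1)\big).\tag{3.12}$$
*In (3.12) the expectation omits the negligible events of Section 3.1.*

*Proof of (3.11).* Take $f$ from Lemma 3.3. To a ray of double slab $i$ starting at $x$, assign the number $iw+f(X_{i-1}(x),(i-1)w)$. Then $G$ equals $0$ on the bottom of $\mathcal C'$ and $nw$ on the top.

Consider a point of slab $i$. Let $Q'$ and $Q$ be the groups containing it in double slabs $i$ and $i+1$. Let $\overline\Psi_Q$ be the mean of $\Psi_i$ on $I_Q$. Since $f$ is $1$-Lipschitz, at this point
$$\big|g_{i+1}-g_i-w-\overline\Psi_Q\big|\le\Delta_{Q'}X_{i-1}+2\Delta_QX_i+\Delta_Q(X_{i-1}\circ\psi_{i-1}).$$
By (3.4), Lemma 2.1 and (G), the right side has norm $O(\varepsilon w)$ in $L^2(\mathbb E\lambda_i)$.

Next, $|\overline\Psi_Q|$ is at most the mean of $w+|c_i|$ on $I_Q$. By (R), this bound has second moment $O(w^2)$ given the part above coarse level $i$. So (G) allows us to replace $\lambda_i(Q)$ by $|I_Q|$. Jensen's inequality then gives
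$$\mathbb E\int(g_{i+1}-g_i)^2d\lambda_i\le\mathbb E\int(w+\Psi_i)^2dx+O(\varepsilon w^2).$$

For the second term of (3.3), we have $(\Delta_Qg_{i+1})^2\le|I_Q|\int_{I_Q}f_X^2\,j_i^2\,dx$. The excess of the weight $r_Q|I_Q|/\beta$ over $1+\varepsilon$ is negligible. To see this, bound $f_X^2$ by $1$ and use (R), (G), (3.2) and admissibility. Thus
$$\mathbb E\,\frac1\beta\sum_Qr_Q(\Delta_Qg_{i+1})^2\le\mathbb E\int f_X(X_i,iw)^2\,j_i^2\,dx+O(\varepsilon).$$

Now $\Psi_i=\int_{(i-1)w}^{iw}f_y(X_i,y)\,dy+O(\delta^{3/8}|c_i|)$. In the quadratic terms we drop this error, and we replace both $dx$ and $j_i^2dx$ by $dX=j_i\,dx$. By Lemma 3.2 the cost is $O(\delta^{3/4}\delta^{1/2}w^2)$ for each $i$. The linear term is given by (3.5).

The sum in (3.3) therefore has mean at most
$$nw^2-w\,\mathbb E\Big[2\Xi(f)-\iint|\nabla f|^2\Big]+O(\delta^{5/4}+\varepsilon)\,nw^2.$$
Apply Lemma 3.3, divide by $(nw)^2$, and let $\varepsilon\to0$.

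*Proof of (3.12).* Write $X^+,j^+,a^+$ for the functions of Section 3.2. Run the same construction downwards:
$$X^-_{n+1}(x)=x,\qquad X^-_i=P(X^-_{i+1}\circ\phi_i).$$
Lemma 2.1 is symmetric in $\phi$ and $\psi$, so Lemma 3.2 holds for $X^-$ as well.

To a ray of double slab $i$ running from $x$ to $x'$, assign the number $\frac12(X^+_{i-1}(x)+X^-_{i+1}(x'))$. Then $G$ descends to a degree one map $\mathcal C'\to\mathbb T$.

Put $\bar\delta=\delta+C\delta^2+o(1)$. Given the sizes and double slab $i$, the parts below and above it are independent. So (3.4) gives, conditionally,
$$\mathbb E(\Delta_Qg_i)^2\le\tfrac14\big[(|I_Q|+|I'_Q|)^2+\bar\delta\,(|I_Q|^2+|I'_Q|^2)\big].$$
By (G), (3.2) and admissibility, the second term of (3.3) has mean at most $w^2(1+\bar\delta/2+O(\varepsilon))$.

By (3.4), (G) and Lemma 3.2, on slab $i$ we have
$$g_{i+1}-g_i=\tfrac12(a^+_{i-1}-a^-_{i+2})$$
up to an error of norm $O(\varepsilon w)$ in $L^2(\mathbb E\lambda_i)$. Here $a^+_{i-1}$ is evaluated at the ancestor of the point, and $a^-_{i+2}$ at the end of its ray.

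By (R), given the part between coarse levels $i-1$ and $i+2$, these two values are independent. Each has mean zero and variance at most $\bar\delta w^2$. So the first term of (3.3) has mean at most $w^2(\bar\delta/2+O(\varepsilon))$.

Since $\sigma Lnw^2/t=\sigma\Lambda^2H/L$, letting $\varepsilon\to0$ proves (3.12). ∎

The first consequence is the order of magnitude of $\sigma$.

**Corollary 3.5.** *We have $\sigma(t)\asymp1/\log t$.*

*Proof.* By Lemma 2.4(1), it suffices to bound $F(t)=\sigma(t)\log t$ from above. Fix a small $\delta$, and take $\Lambda=k/20$ and $L=\lceil H(\log H)^5\rceil$. Write $T=T(t)$.

If $F(T)\to\infty$ along a sequence, then $\Lambda$ is admissible by (3.2). In that case (3.11) and Lemma 2.4(2) give $\sigma(H)\le(1-\delta/2)\sigma(T)$ eventually. On the other hand, $\log H=(1+\pi\delta/20+o(1))\log T$.

Hence there is an $M$ such that, for large $T$, $F(T)\ge M$ implies $F(H)\le F(T)$. By Lemma 2.4(3), we always have $F\le2F(T)$ on $[T,H]$. Iterating $T\mapsto H$ shows that $F$ is bounded. ∎

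### 3.4 Flatness

Call a sequence of scales $t$ *stable* if $\sigma(2t)\ge(1-o(1))\,\sigma(T(t))$ along it.

**Proposition 3.6.** *Along a stable sequence, let $\sigma=\sigma(T(t))$ and $2tk^5\le L\le4t^2$. Let $\Phi$ be the uniformizing map of $\mathcal C(L,2t)$, normalized as in Theorem 1.3. Then for every $M$,*
$$\sup_{|x|\le Mt/\sigma}\Big|\Phi-\frac{\sigma x+is}{2t}\Big|\longrightarrow0\qquad\text{in probability.}$$
*Moreover, $\Lambda=1/\sigma$ is admissible.*

*Proof.* Write $\Phi=a+iy$, so that $y=U/2t$. We regard all functions as functions of $(a,y)$.

Cut the cylinder into narrow tubes, starting from a uniform edge. Let $u'$ be the block potential at scale $T(t)$, constructed separately inside each narrow tube. By Lemma 2.4(2) and stability,
$$\mathbb E\mathcal D(u'-U)=\mathbb E\mathcal D(u')-\mathbb E\mathcal D(U)=o(\sigma Lt).$$
Put $\hat y=u'/2t$. By rotation invariance, for every $M$,
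$$\mathbb E\int_{\{|x|\le Mt/\sigma\}}|\nabla(\hat y-y)|^2\longrightarrow0.\tag{3.13}$$
The same holds with $u$ in place of $u'$.

Let $\hat x$ be $\sigma/2p_0$ times the sum of the cutoffs of the open narrow tubes, normalized to vanish at the origin. The region in (3.13) contains of order $1/\sigma\asymp k$ narrow tubes. So on this region $\hat x$ has bounded energy, and $\hat x-\sigma x/2t\to0$ uniformly, by the law of large numbers.

By (3.13) and the argument for Lemma 2.4(4), every continuous compactly supported $\varphi$ satisfies
$$\iint\varphi(\hat x,\hat y)\,da\,dy=\int\varphi(\hat x,\hat y)|\nabla\hat y|^2+o(1)\longrightarrow\iint\varphi\tag{3.14}$$
in probability.

*Compactness.* The region $\{|\hat x|\le M+1\}$ has bounded area, and $\hat x$ has bounded energy on it. By the coarea formula, $\{|\hat x|\le M\}$ lies between two crosscuts of the strip of bounded length. Hence it is a bounded set.

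Every point lies on a curve crossing the strip on which $\hat x$ varies by $o(1)$, namely a curve in its narrow tube, continued along a ray. Every point also lies on an unbounded curve on which $\hat y$ varies by $o(1)$, namely a level set of $s$. So the oscillation of either function on a small disk is at most its oscillation on the boundary circle, plus $o(1)$. The length-area argument now shows that both functions are asymptotically equicontinuous.

Since $\hat y=y$ on the boundary, (3.13) gives $\hat y\to y$ locally uniformly. Along a subsequence, $\hat x$ converges in law to a limit $\hat x_\infty$, locally uniformly and weakly in $W^{1,2}_{\rm loc}$.

*Identification of the limit.* Along each level, $\hat x$ is nondecreasing up to $o(1)$. The levels converge to horizontal lines, so $\hat x_\infty(\cdot,y)$ is nondecreasing. By (3.14) it preserves Lebesgue measure. Hence $\hat x_\infty=a-c(y)$ for some function $c$ with $c(0)=0$.

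For smooth compactly supported $\varphi$ and $\theta$, we have
$$\int\varphi(\hat x)\,\theta(\hat y)\,\nabla\hat x\cdot\nabla\hat y\longrightarrow-\int\varphi\int\theta\,c'.$$
In each narrow tube, replace $\varphi(\hat x)$ by the value of $\varphi(\sigma x/2t)$ on its left side. This changes the integral by $o(1)$. It turns the integral into a sum of $O(1/\sigma)$ independent terms. By the Cauchy–Schwarz inequality, each term has second moment $O(\sigma^2k\cdot\sigma)=O(\sigma^2)$. The variance of the sum therefore tends to $0$, and $c$ is deterministic.

The ray from the origin converges to the curve $a=c(y)$. By reflection symmetry, the path from the origin that always takes the leftmost upward edge converges to $a=-c(y)$. The number of edges between these two paths is a critical branching process with immigration. So it stays $O(t)$ in probability. On the other hand, the tube above $\varepsilon t/\sigma$ edges has width much larger than $t$ throughout. The two curves must therefore coincide, and $c=0$. This proves the first claim.

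*Admissibility.* Consider the group containing the origin. By the first claim, its image is asymptotically a rectangle of height $1$ and width $\sigma b/2t$. Take as cutoff a truncated linear function of $a$.

The weight $\alpha_i$ has asymptotic mean $1/2$ on the rectangle, so the weighted energy is $(1+o(1))\,t/(\sigma b)$. The gradient of the cutoff is bounded and orthogonal to $\nabla y$. So by (3.13) for $u$, its component along $\nabla u$ tends to $0$ in $L^2$. With $\Lambda=1/\sigma$ this gives $r_Q\le1+o(1)$ in probability. ∎

*Proof of Theorem 3.1.* We first find stable scales. Starting from any large $t_0$, define $t_{l+1}$ by $2t_{l+1}=T(t_l)$, for $l\le(\log t_0)^{1/4}$. The product of the ratios $\sigma(2t_l)/\sigma(T(t_l))$ telescopes, and it is bounded below by Corollary 3.5. So one of these ratios is at least $1-C(\log t_0)^{-1/4}$. Thus there is a stable sequence containing, for every $t_0$, a scale $t$ with $\log t\sim\log t_0$.

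Let $t$ belong to this sequence, and take $\Lambda=1/\sigma(T(t))\sim1/\sigma(t)$. Fix a small $\delta$. Choose $H$ in the same sequence satisfying (3.1), and let $L=\lceil H(\log H)^5\rceil$.

By Proposition 3.6 we may apply Proposition 3.4. By Lemma 2.4(2), (3.11) bounds $\sigma(H)$ from above. Together with Jensen's inequality, (3.12) bounds it from below. We obtain
$$\frac1{\sigma(H)}=\frac{1+\delta+O(\delta^{17/16})+o(1)}{\sigma(t)}.$$
Since $\log H-\log t\sim\pi\delta/\sigma(t)$, this says that for large $t$,
$$\frac1{\sigma(H)}-\frac1{\sigma(t)}=\big(1+O(\delta^{1/16})\big)\,\frac{\log H-\log t}\pi.$$

Iterate $t\mapsto H$, and use Lemma 2.4(3) for the intermediate scales. All limit points of $\sigma(t)\log t$ are then within $O(\delta^{1/16})$ of $\pi$. Let $\delta\to0$. ∎

*Proof of Theorem 1.3.* By Theorem 3.1, the sequence of all powers of $2$ is stable, and $\sigma(T(t))\sim\pi/\log t$. Apply Proposition 3.6 with $t/2$ in place of $t$. ∎

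### 3.5 The conformal radius

We begin with the level sizes of $\mathcal T$.

**Lemma 3.7.** *Almost surely, $h/(\log h)^2\le Z_h\le h(\log h)^2$ for all large $h$. Moreover, in probability,*
$$\sum_{h\le r}\frac{\log h}{Z_h}\sim\frac12(\log r)^2.$$

*Proof.* The unconditioned tree survives $h$ generations with probability $1/(h+1)$. Given survival, its size is geometric with mean $h+1$. Weighting by $Z_h$ gives, for $h'\ge h\ge2$,
$$\mathbb EZ_h=2h+1,\quad\mathbb E\frac1{Z_h}=\frac1{h+1},\quad\mathbb E\frac1{Z_h^2}\le\frac{C\log h}{h^2},\quad\mathbb E\Big[\frac1{Z_{h'}}\,\Big|\,Z_h\Big]\le\frac1{h'-h+1}.$$
Also, $Z_h$ is a submartingale and $1/Z_h$ is a supermartingale. The first claim follows from the maximal inequalities on dyadic ranges and the Borel–Cantelli lemma.

The mean of the sum is asymptotic to $\frac12(\log r)^2$. For the second moment, split the pairs $h\le h'$ into three classes.

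* Pairs with $h'-h\le h/\log r$ contribute $O((\log r)^3)$, by the Cauchy–Schwarz inequality.
* Pairs with $h/\log r<h'-h\le h\log r$ contribute $O((\log r)^3\log\log r)$.
* For all other pairs, $\mathbb E[1/(Z_hZ_{h'})]\le(1+o(1))/(hh')$.

So the variance is $o((\log r)^4)$. ∎

*Proof of Theorem 1.1.* Let $A_r$ be the annulus between levels $1$ and $r$. By Koebe's theorem, $\log\operatorname{CR}(B_r)=2\pi\operatorname{mod}A_r+O(1)$.

Fix a small $\delta$. Define levels $h_1=1<h_2<\cdots$ as follows. Let $L_j=Z_{h_j}$. Let $H_j$ be the largest power of $2$ not exceeding $1+L_j/\sqrt{\log(2L_j)}$. Put $h_{j+1}=h_j+\lceil(1-\delta)H_j\rceil$.

Let $t_j$ be a power of $2$ comparable to $H_j^{1/(1+\delta)}$. Let $\mathcal C_j$ be the cylinder between heights $h_j+t_j$ and $h_j+t_j+H_j$. Set
$$m_j=\frac{H_j\log L_j}{\pi L_j}\asymp\sqrt{\log L_j}.$$
For large $L_j$ we are in the setting (3.1), with the admissible choice $\Lambda\sim(\log t_j)/\pi$. On a regular cylinder, the weight $Z_H/L$ is $1+o(1)$.

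Given the past, one of the negligible events of Section 3.1 occurs at step $j$ with probability $O((\log L_j)^{-10})$. By Lemma 3.7, eventually at most $O(i^3)$ of the $h_j$ lie in $[2^i,2^{i+1}]$. By the conditional Borel–Cantelli lemma, these events occur only finitely often. Regularity and Lemma 3.7 then give, in probability,
$$(1-\delta)\sum_{h_j\le r}m_j\sim\frac{(\log r)^2}{2\pi}.\tag{3.15}$$

*Lower bound.* For large $j$, use the block potential as a test function. By Lemma 2.4(4) and Theorem 3.1, any $h\ge\delta H_j/2$ consecutive layers between heights $h_j$ and $h_j+H_j+2t_j$ have modulus at least
$$(1-C\delta)\,m_j\,h/H_j.\tag{3.16}$$
Moduli of nested annuli are superadditive. So (3.15) gives $\operatorname{mod}A_r\ge(1-C\delta)(\log r)^2/2\pi$ with probability tending to $1$.

*Upper bound.* For large $j$, the cylinders $\mathcal C_j$ and $\mathcal C_{j+1}$ share at least $\delta H_j/2$ layers. By (3.16), their overlap has modulus at least $1$.

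Extend $A_r$ to the top of the last $\mathcal C_j$ with $h_j\le r$, and uniformize it by a flat cylinder. By Teichmüller's theorem, each overlap with large $j$ contains a horizontal circle. The region between two consecutive circles lies in a single $\mathcal C_j$. Therefore
$$\operatorname{mod}A_r\le O(1)+\sum_{h_j\le r}\operatorname{mod}\mathcal C_j.$$

Off the negligible events, and for large $L_j$, the excess $\operatorname{mod}\mathcal C_j-(1-C\delta)m_j$ is nonnegative by (3.16). By (3.12), its conditional mean is at most $C'\delta m_j$. Stop the sum when $\sum m_j$ exceeds $(\log r)^2$ and apply Markov's inequality. The total excess is then at most $\sqrt\delta\,(\log r)^2$, with probability at least $1-C\sqrt\delta-o(1)$.

Combining the two bounds with (3.15) and letting $\delta\to0$, we conclude that $2\pi\operatorname{mod}A_r/(\log r)^2\to1$ in probability. ∎

## Appendix A From the surface to the graph

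Here we prove Corollary 1.2. The linear interpolation of a function on the vertices has Dirichlet energy at most $1/\sqrt3$ times its discrete energy. Hence $R_r\le1+\operatorname{mod}A_r/\sqrt3$, and Theorem 1.1 gives the upper bound. The lower bound needs more care, because the degrees are unbounded.

Almost surely, there is an $h_0$ such that $Z_{h+1}/Z_h\in[1/2,2]$ for all $h\ge h_0$. Condition on the sizes, and work on the annulus between levels $h_0$ and $r$. Its modulus is $\operatorname{mod}A_r+O(1)$.

Let $U$ be the harmonic function on this annulus with boundary values $0$ and $1$. Let $e$ be the probability measure $|\nabla U|^2/\mathcal D(U)$, and write $e(v)$ for the mass of the triangles containing the vertex $v$.

Give each interior vertex the mean value of $U$ on one incident triangle, and keep the boundary values. By the Poincaré inequality, this function on the vertices has discrete energy at most
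$$C\,\mathcal D(U)\sum_v\deg(v)^2e(v).$$
It therefore suffices to bound $S=\mathbb E\sum_v\deg(v)^2e(v)$ by an absolute constant. Note that $S$ is finite, since the sizes are fixed.

**Windows.** A *$j$-window* is a string of $2^{j+1}$ consecutive triangles in a layer. If the layer has between $2^j$ and $2^{j+1}$ triangles, a $j$-window is the whole layer, cut at an edge. Put $\theta_j=\frac14-\frac1j$. Call a $j$-window *bad* if one type of triangle has frequency at least $\theta_{j+1}$ in the window, but less than $\theta_j$ among its first $2^j$ triangles.

Given everything except the order of the triangles inside a window, that order is uniform. By Hoeffding's inequality, the conditional probability that the window is bad is at most $2\exp(-2^j/(j+1)^4)$.

A vertex of large degree $D$ is the apex of a run of at least $D/3$ triangles of one type. Consider the windows starting at the beginning of this run. The other type has frequency $0$ in the run and at least $1/3$ in the whole layer. So one of these windows is a bad $j$-window with $2^j\ge D/10$.

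**Reordering.** Let $I$ be a $j$-window, and let $I^+$ be the union of the triangles meeting it. Any ordering of $I$ can be drawn in a fixed trapezoid of height $1$ with unit horizontal edges. So the surfaces given by two orderings are related by a $K$-quasiconformal map, with $K\le2^{Cj}$, which is an isometry off $I$.

Let $\mathcal D'$, $U'$ and $e'$ refer to the second ordering. Harmonicity gives
$$\mathcal D'(U'-U)=(\mathcal D-\mathcal D')(U,U'-U).$$
The two forms agree off $I$ and are comparable within a factor $K$. It follows that $e'(I^+)\le CK^4e(I^+)$, and the same holds with the orderings exchanged. Averaging over the orderings,
$$\mathbb E\big[e(I^+);\,I\text{ bad}\big]\le2^{Cj}\exp\big(-2^j/(j+1)^4\big)\,\mathbb E\,e(I^+).$$

A vertex $v$ lies in at most $C2^j\deg(v)$ of the $j$-windows. Hence, for every large $D_0$,
$$S\le3D_0^2+S\sum_{2^j\ge D_0/10}2^{C'j}\exp\big(-2^j/(j+1)^4\big).$$
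Choose $D_0$ so that the last sum is at most $1/2$. Then $S\le6D_0^2$, which completes the proof. ∎
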